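# Random Contraction Beyond Quotient-Bounded Polymatroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chandrasekaran, Chekuri and Zhu showed that random contraction finds minimum or near-minimum quotients in quotient-bounded polymatroids, and asked for further tractable families. We replace their condition by a weaker one, which says that a random sample of elements is unlikely to miss a quotient. Under this condition we give a randomized PTAS that contracts elements according to their influence on the failure of a sample. As a consequence, there is a PTAS for finding a cocircuit or a circuit that meets the fewest hedges in any regular matroid, or in any bounded-rank perturbation of one, with no bound on the hedge sizes. For minor-closed families of $k$-polymatroids representable over a finite field, the condition marks the exact boundary of tractability. Families that satisfy it admit an exact randomized polynomial-time algorithm. In every other family the problem is NP-hard to approximate within any constant.

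## 1 Introduction

Karger's contraction algorithm [16] finds a minimum cut of a graph by contracting random edges. It works because a minimum cut is no larger than the average degree. Chandrasekaran, Chekuri and Zhu [1] formulated this inequality for polymatroids. They showed that it explains the known contraction algorithms for hypergraphs and hedgegraphs.

The inequality does not explain every tractable case. It fails for cographic matroids, whose minimum quotients are the shortest cycles of a graph. Yet shortest cycles are easy to find, and even a cycle with the fewest colors can be approximated by a PTAS [8]. This paper identifies a property that covers both cuts and cycles and determines how far it extends.

**Polymatroids, quotients and cuts.** A *polymatroid* is a monotone submodular function $f:2^{\mathcal N}\to\mathbb Z_{\ge0}$ with $f(\emptyset)=0$. We write $n=|\mathcal N|$, and we call $r=f(\mathcal N)$ its *rank*. It is a *$k$-polymatroid* if $f(e)\le k$ for all $e$. A set is *closed* if adding any new element increases its value. A *quotient* is the complement of a closed set. In Min-Quotient we are given an evaluation oracle for a polymatroid of positive rank, and we seek a smallest non-empty quotient. Its size is denoted by $q(f)$, or by $q$.

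Call $D\subseteq\mathcal N$ a *cut* if $f(\mathcal N\setminus D)<r$. Every non-empty quotient is a cut. Every cut $D$ contains a non-empty quotient, namely the complement of the closure of $\mathcal N\setminus D$. So it suffices to find small cuts.

A minor-closed family is *$c$-quotient-bounded* [1] if each member of positive rank satisfies $q\le c\sum_e f(e)/r$.

**Hedges in a matroid.** Let $M$ be a matroid on $m$ elements. Let $\mathcal N$ be a collection of subsets, called *hedges*, that cover its ground set. The *hedge polymatroid* is $f(S)=r_M(\bigcup_{h\in S}h)$. Here Min-Quotient asks for a cocircuit of $M$ that meets the fewest hedges.

For graphic $M$ this is the hedge cut problem of [13]. For cographic $M$ it is the hedge cycle problem of [8]. The second family is not quotient-bounded. Indeed, a connected cubic graph with $m$ edges can have girth $\Omega(\log m)$, while its cographic matroid has rank $m/3+1$.

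**Reliable polymatroids.** The *sample at time $t$* is a random set $Z_t$ that contains each element independently with probability $1-e^{-t}$. Put
$$u_f(t)=\Pr[f(Z_t)<r].$$
The sample misses a fixed minimum quotient with probability $e^{-qt}$, so $u_f(t)\ge e^{-qt}$. Our condition is an approximate converse.

**Definition 1.** Let $K\ge\max\{n,4\}$ and $0<\gamma\le1$. A polymatroid $f$ is *$(K,\gamma)$-reliable* if every restriction $g$ of $f$ with the same rank satisfies
$$u_g(t)\le K e^{-\gamma\,q(g)\,t}\qquad\text{for all }t\ge0.$$
A family is *reliable* if this holds for all its members of positive rank, with a fixed $\gamma$ and with $K$ polynomial in $n+r$.

Every quotient-bounded family is reliable, by Lemma 1 below.

**On contracting by influence.** The algorithms of [1] treat $e$ as large when $f(e)$ is a constant fraction of $r$, and they measure progress by the rank. This needs the rank to fall at a steady rate, which fails for cycles. We treat $e$ as large when it is often the only obstacle to spanning, *conditioned on a sample failing to span*. We measure progress by the logarithm of the failure probability. In a reliable polymatroid the relevant failure probabilities are inverse polynomials, so the conditioning can be done by rejection sampling.

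### 1.1 Our Results

1. For $(K,\gamma)$-reliable polymatroids with fixed $\gamma$, we find a $(1+\varepsilon)$-approximate minimum quotient in randomized time $K^{O(\log^2(2/\varepsilon))}$ (Theorem 1).

2. Hedge polymatroids of regular matroids, and of their bounded-rank perturbations, are reliable (Theorem 2). This gives a PTAS for the hedge cocircuit and hedge circuit problems in these matroids. To our knowledge, polynomial-time schemes for unrestricted hedges were previously available only for quotient-bounded classes [1, 13] and for cycles in graphs [8]. Under ETH there is no exact polynomial-time algorithm, even for graphic matroids [15].

3. We classify the minor-closed families of $k$-polymatroids representable over a finite field of characteristic $p$ (Theorem 3). The only obstruction is that, for some $j$, the family contains $j\cdot r_M$ for every $\mathbb F_p$-representable matroid $M$. Without this obstruction the family is reliable, and Min-Quotient is solvable exactly in randomized polynomial time. With it, the family is not reliable and the problem is NP-hard to approximate.

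| Family | Guarantee | Reference |
|---|---|---|
| Quotient-bounded | PTAS | [1] |
| Reliable | PTAS | Theorem 1 |
| Hedges in perturbed regular matroids | PTAS | Corollary 1 |
| Linear $k$-polymatroids, no obstruction | Exact, polynomial time | Theorem 3 |
| Linear $k$-polymatroids, with the obstruction | No constant factor unless NP = RP | Theorem 3 |

For $k=1$, the third result includes the randomized form of the conjecture of Geelen, Gerards and Whittle [10] that girth is computable in polynomial time in every proper minor-closed class of binary matroids. The polymatroid statement is not obtained by splitting elements into vectors. For example, the 2-polymatroids $r_M(S)+|S|$, with $M$ binary, form a family without the obstruction, but splitting them produces all binary matroids as minors.

Our results have two limits. For hedges of unbounded size we reach perturbed regular matroids, and not every proper minor-closed class. Also, on quotient-bounded families the exponent $\log^2(2/\varepsilon)$ is worse than the exponent $\log(1/\varepsilon)$ of [1].

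### 1.2 Related Work

Karger [17] extended his sampling arguments to matroids. Cong, Xu and Zhao [4, 5] gave deterministic algorithms for matroids with a bounded ratio of cogirth to density or strength. Geelen and Kapadia [12] computed girth and cogirth in perturbed graphic matroids. Near-minimum circuits of regular matroids were counted in [14, 20] and enumerated by random deletion in [2]. These works treat individual elements, whereas hedges can produce superpolynomially many optimal solutions.

We borrow several ideas. The choice between taking all large elements and contracting one of them is due to Ghaffari, Karger and Panigrahi [13]. Lemma 6 is the path argument of Fomin, Golovach, Korhonen, Lokshtanov and Stamoulis [8]. Counting light circuits through Seymour's decomposition, and repeatedly doubling the minimum weight, follow Gurjar, Thierauf and Vishnoi [14]. Davies, Hatzel, Knauer, McCarty and Ueckerdt [6] studied girth through the shatter function of fundamental circuits, and Lemma 9 adapts that approach. For matroids, the polynomial growth in Lemma 8 is a case of a theorem of Geelen and Kabell [11].

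## 2 Preliminaries

For $Z\subseteq\mathcal N$, the *deletion* $f_{\setminus Z}$ is the restriction of $f$ to $\mathcal N\setminus Z$. The *contraction* is $f_Z(S)=f(S\cup Z)-f(Z)$. The cuts of $f_Z$ are the cuts of $f$ that avoid $Z$, and the same holds for quotients. If $L$ is not a cut, then $D$ is a cut of $f_{\setminus L}$ exactly when $D\cup L$ is a cut of $f$.

The union of independent samples at times $t$ and $t'$ is a sample at time $t+t'$. We use this to expose a sample in stages. We assume exact sampling of real numbers; polynomial precision suffices throughout.

**Lemma 1.** *Suppose every contraction $g$ of $f$ satisfies $\sum_e g(e)\ge\lambda\cdot\mathrm{rank}(g)$. Then $u_f(t)\le re^{-\lambda t}$. In particular, $c$-quotient-bounded families are reliable with $\gamma=1/c$.*

*Proof.* Let $\rho(t)$ be the expected rank of $f_{Z_t}$. Each unsampled element is sampled at rate one, so
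$$\rho'(t)=-\mathbb E\sum_e f_{Z_t}(e)\le-\lambda\rho(t).$$
Hence $u_f(t)\le\rho(t)\le re^{-\lambda t}$. Contraction does not decrease the minimum cut size, so in a $c$-quotient-bounded family we may take $\lambda=q/c$. ∎

A family $\mathcal H$ of functions from a set $X$ to an alphabet $\Sigma$ has a *$d$-cube* if there are $Y\subseteq X$ with $|Y|=d$ and symbols $\alpha\ne\beta$ such that every function $Y\to\{\alpha,\beta\}$ is the restriction of a member of $\mathcal H$.

**Lemma 2.** *For every $d$ and every finite $\Sigma$ there is a constant $a$ such that a family with no $d$-cube has at most $(|X|+2)^a$ members.*

*Proof.* The Natarajan dimension $D$ of $\mathcal H$ is the largest size of such a set $Y$ when each point of $Y$ may use its own pair of symbols. Natarajan's lemma [18] gives $|\mathcal H|\le|X|^D|\Sigma|^{2D}$. If there is no $d$-cube, then $D<d|\Sigma|^2$ by the pigeonhole principle. ∎

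## 3 Min-Quotient in reliable polymatroids

This section proves the following theorem.

**Theorem 1.** *There is a randomized algorithm that takes $K$, $\gamma$, $\varepsilon\in(0,1]$ and an evaluation oracle for a $(K,\gamma)$-reliable polymatroid. With high probability it returns a non-empty quotient of size at most $(1+\varepsilon)q$. Its running time is*
$$K^{O\left(\gamma^{-3}\log(2/\varepsilon)\log(2/(\gamma\varepsilon))\right)}.$$

The algorithm builds a cut in phases. Each phase finds a set that lies mostly inside a minimum cut and covers a constant fraction of it.

### 3.1 Randomized Algorithm

Suppose for now that $q$ is known, and put $T=(2/\gamma)\ln K$. Let $R_s$ contain each element independently with probability $e^{-s/q}$. For a set $Z$ of contracted elements, define
$$u(Z,s)=\Pr[R_s\setminus Z\text{ is a cut}].$$
Fix a minimum cut $Q$. If $Z\cap Q=\emptyset$, then
$$e^{-s}\le u(Z,s)\le Ke^{-\gamma s}.\tag{1}$$
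For such $Z$, define the *influence* of an element $e$ and the *potential* of $Z$ by
$$x_e=\frac1T\int_0^T\Big(1-\frac{u(Z+e,s)}{u(Z,s)}\Big)ds,\qquad \Psi(Z)=-\frac1T\int_0^T\ln u(Z,s)\,ds.$$

The influence is a probability. Choose $s$ uniformly from $[0,T]$, and sample $R=R_s\setminus Z$ conditioned on being a cut. Then $x_e$ is the probability that $R-e$ is not a cut.

By (1), one conditional sample takes at most $e^T=K^{2/\gamma}$ trials in expectation. So in time $K^{O(1/\gamma)}$ we can compute estimates $\tilde x_e$ that are all within $\gamma/32$ of $x_e$, with probability at least $1-1/(2n)$. A run that exceeds this time bound is aborted.

**Algorithm 1 (one phase).** Start with $Z=\emptyset$ and repeat the following steps while $Z\ne\mathcal N$.

1. Estimate the influences, and let $L=\{e\notin Z:\tilde x_e\ge3\gamma/32\}$.
2. If $|L|<\gamma q/4$, add a uniformly random element of $\mathcal N\setminus Z$ to $Z$.
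3. Otherwise toss a fair coin. On heads, return $L$. On tails, add a uniformly random element of $L$ to $Z$.

There are at most $n$ iterations, so a phase takes time $K^{O(1/\gamma)}$.

### 3.2 Success Probability Analysis

**Lemma 3.** *If $Z\cap Q=\emptyset$, then:*

- *(a) $0\le\Psi(Z)\le T/2$;*
- *(b) $\Psi(Z+e)\ge\Psi(Z)+x_e$ for every $e\notin Q$;*
- *(c) $\sum_e x_e\ge\gamma q/2$.*

*Proof.* Part (a) follows from $e^{-s}\le u(Z,s)\le1$. Part (b) follows from $-\ln y\ge1-y$.

For (c), regard $u$ as a multilinear function of the inclusion probabilities $p_e=e^{-s/q}$. Then $p_e\,\partial u/\partial p_e=u(Z,s)-u(Z+e,s)$. The chain rule gives Russo's formula,
$$-\frac{\partial}{\partial s}\ln u(Z,s)=\frac1q\sum_e\Big(1-\frac{u(Z+e,s)}{u(Z,s)}\Big).$$
Now $u(Z,0)=1$, and $u(Z,T)\le Ke^{-\gamma T}=e^{-\gamma T/2}$ by (1). Integrating over $[0,T]$ proves (c). ∎

**Lemma 4.** *Let $0<\eta\le1/2$. With probability at least $\frac14K^{-16\gamma^{-2}\ln(2/\eta)}$, Algorithm 1 returns a set $L$ with*
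$$|L|\ge\gamma q/4\qquad\text{and}\qquad|L\setminus Q|\le\eta|L|.$$

*Proof.* Put $C=(16/\gamma)\ln(2/\eta)$, so that $C\ge8/\gamma$. We show by downward induction on $|Z|$ that the success probability from any state $Z$ disjoint from $Q$ is at least
$$\frac12\Big(1-\frac1{2n}\Big)^{n-|Z|}e^{C(\Psi(Z)-T/2)}.\tag{2}$$
Let $b$ be this expression with the exponent $n-|Z|$ lowered by one. By Lemma 3(a), $b\le1/2$. It suffices to show that the success probability is at least $b$ whenever the current estimates are accurate.

Accuracy gives $x_e\ge\gamma/16$ on $L$ and $x_e<\gamma/8$ outside $L$. By induction and Lemma 3(b), after contracting any $e\notin Q\cup Z$ the success probability is at least $be^{Cx_e}$. There are three cases.

*Case 1: $|L|<\gamma q/4$.* Then $\sum_{e\in Q}x_e\le|L|+\gamma q/8<3\gamma q/8$. Elements of $Z$ have influence zero, so Lemma 3(c) gives $\sum_{e\notin Q\cup Z}x_e\ge\gamma q/8$. With $n'=n-|Z|$, the success probability is at least
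$$\frac b{n'}\sum_{e\notin Q\cup Z}(1+Cx_e)\ge b\cdot\frac{n'-q+C\gamma q/8}{n'}\ge b.$$

*Case 2: $|L|\ge\gamma q/4$ and $|L\setminus Q|\le\eta|L|$.* The algorithm returns $L$ with probability $1/2\ge b$.

*Case 3: $|L|\ge\gamma q/4$ and $|L\setminus Q|>\eta|L|$.* With probability at least $\eta/2$ it contracts an element of $L\setminus Q$. The success probability is therefore at least $(\eta/2)\,b\,e^{C\gamma/16}=b$.

When $Z=\mathcal N\setminus Q$, only Case 2 can occur, and this starts the induction. At $Z=\emptyset$, the bound (2) is at least $\frac14e^{-CT/2}=\frac14K^{-C/\gamma}$. ∎

### 3.3 Completing the Cut

Let $q_L$ be the least number of elements that must be added to $L$ to obtain a cut. If $q_L>0$, then $f_{\setminus L}$ is again $(K,\gamma)$-reliable, and its minimum cut has size $q_L$.

A successful phase gives
$$q_L\le|Q\setminus L|\le q-(1-\eta)|L|\le(1-\gamma/8)q.$$
Fix $\rho\in(0,1/2]$. Run $\lceil(8/\gamma)\ln(1/\rho)\rceil$ phases, deleting each returned set, and stop early if the deleted elements form a cut. Before each phase, guess the current optimum uniformly from $\{1,\dots,n\}$. Summing the inequality above over the phases, the union $L$ of the returned sets satisfies
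$$|L|\le\frac q{1-\eta}\qquad\text{and}\qquad q_L\le\rho q\tag{3}$$
with probability $K^{-O(\gamma^{-3}\log(1/\eta)\log(1/\rho))}$.

Continuing in this way until $q_L=0$ would take quasi-polynomial time. We avoid this by testing the progress made.

**Lemma 5.** *A cut of size at most $12q/\gamma$ can be found with high probability in time $K^{O(\gamma^{-3}\log(2/\gamma))}$.*

*Proof.* We first estimate $q$. For $\ell\ge q$ we have $u_f((\ln K)/\ell)\ge1/K$. For $\ell\le\gamma q/3$ we have $u_f((\ln K)/\ell)\le1/K^2$. Since $K\ge4$, polynomially many samples distinguish these two cases with high probability.

Let $\ell^*$ be the least positive integer for which the test reports the first case. Then $\tilde q=3\ell^*/\gamma$ satisfies $q\le\tilde q\le3q/\gamma$.

Now repeat the procedure behind (3), with $\eta=1/2$ and $\rho=\gamma/6$. Accept its output $L$ if $|L|\le2\tilde q$ and the estimate of $q_L$ is at most $\tilde q/2$. The estimate is taken to be zero when $L$ is a cut. Every run satisfying (3) is accepted when the estimates are accurate.

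Delete the accepted set and continue with the new estimate. The estimates halve, so we obtain a cut after $O(\log(n/\gamma))$ rounds. Its size is at most four times the first estimate. The running times of the rounds add, which gives the stated bound. ∎

*Proof of Theorem 1.* Run the procedure behind (3) with $\eta=\varepsilon/4$ and $\rho=\gamma\varepsilon/24$. Complete its output to a cut by Lemma 5. If (3) holds, the resulting cut has size at most
$$\frac q{1-\varepsilon/4}+\frac{12}\gamma\cdot\rho q\le(1+\varepsilon)q.$$
Repeat enough times to succeed with high probability, and return a non-empty quotient inside the smallest cut found. ∎

Apart from this last step, the proof uses only that supersets of cuts are cuts.

## 4 Hedges in regular matroids

We identify a binary matroid with the row space $\mathcal C\subseteq\mathbb F_2^E$ of a representation, and we call its vectors *words*. A binary matroid is *within distance $p$ of a regular matroid* if the two row spaces have a common subspace of codimension at most $p$ in each. Adding a matrix of rank at most $p$ to a binary representation of a regular matroid gives such a matroid. The property is preserved by duality.

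**Theorem 2.** *Let $M$ be an $m$-element binary matroid within distance $p$ of a regular matroid. Every hedge polymatroid of $M$ with $n$ hedges is $(K,\gamma)$-reliable with $K=O(m^7+2^p+n)$ and $\gamma=1/(16(p+1))$.*

**Corollary 1.** *Fix $p$. Given a rank oracle for such a matroid and a family of hedges, a cocircuit or a circuit that meets at most $1+\varepsilon$ times the minimum number of hedges can be found in randomized time $(m+n)^{O(\log^2(2/\varepsilon))}$.*

The corollary follows by applying Theorem 1 to $M$ or to $M^*$. The algorithm needs neither the perturbation nor a decomposition.

The *cost* of a word is the number of hedges that meet its support. A word *survives* if no sampled hedge meets its support. Let $\sigma(\mathcal C,t)$ be the probability that some nonzero word of $\mathcal C$ survives at time $t$.

For a full-rank restriction $g$ of a hedge polymatroid, $q(g)$ is the least cost of a nonzero word with respect to the remaining hedges, and $u_g(t)=\sigma(\mathcal C,t)$. So we fix an arbitrary family of hedges under which every nonzero word costs at least $q>0$, and we bound $\sigma$.

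### 4.1 Cycles and Cosets

**Lemma 6.** *If $\mathcal C$ is the cycle space of a graph with $\mu$ edges, then $\sigma(\mathcal C,t)\le4\mu^2e^{-qt/2}$.*

*Proof.* Any two vertices are joined by at most one path of cost less than $q/2$, since two such paths would contain a cycle of cost less than $q$.

Walk along a cycle, and stop after the first edge at which the cost reaches $q/2$. This walk is determined by its first vertex and its last directed edge. So there are at most $4\mu^2$ such walks. Each survives with probability at most $e^{-qt/2}$, and every surviving cycle contains a surviving walk. ∎

**Lemma 7.** *Let $\mathcal C_1$ have codimension at most $p$ in a binary space $\mathcal D$. The probability that some word of $\mathcal D$ of cost at least $\theta$ survives at time $t$ is at most $\sigma(\mathcal C_1,t/2)+2^pe^{-\theta t/2}$.*

*Proof.* Expose the sample in two stages of length $t/2$. The survivors of the first stage form a subspace. If this subspace meets $\mathcal C_1$ only in zero, it has at most $2^p$ words. A union bound over these words handles the second stage. ∎

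### 4.2 Regular Matroids

A *cycle* of a binary matroid is a disjoint union of circuits. We use Seymour's decomposition theorem [19] in the tree form of Dinitz and Kortsarz [7].

**Decomposition theorem.** *For every regular matroid $N$ on $E$ there are a tree and binary matroids $N_v$, one for each node, with the following properties.*

- *Each $N_v$ is graphic, is cographic, or arises from $R_{10}$ by adding parallel elements and deleting elements.*
- *Matroids at nonadjacent nodes are disjoint. Matroids at adjacent nodes share nothing, one element that is a loop of neither, or a triangle of both.*
- *$E$ is the set of unshared elements. The cycles of $N$ are the intersections with $E$ of those sets that meet every $N_v$ in a cycle.*

**Proposition 1.** *If $\mathcal C$ is the row space of an $m$-element regular matroid $M$, then $\sigma(\mathcal C,t)\le O(m^7)\,e^{-qt/8}$.*

*Proof.* The space $\mathcal C$ is the cycle space of the regular matroid $N=M^*$. Root a decomposition tree of $N$. Let $S_v$ be the set that $v$ shares with its parent, with $S_v=\emptyset$ at the root. Let $E_v$ be the set of elements of $E$ that occur in the subtree of $v$.

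*Partial words.* Consider the sets of elements of the subtree of $v$ that meet each of its matroids in a cycle. Their intersections with $E_v$ form a space $\mathcal D_v$. The *syndrome* of such a set is its intersection with $S_v$, taken modulo $S_v$ when $S_v$ is a triangle. Syndromes form a space of dimension at most two.

The syndrome depends only on the word in $\mathcal D_v$. To see this, suppose the word is zero. By induction, the set meets each child's shared set in nothing or in a whole triangle. Removing these triangles leaves a cycle of $N_v$ inside $S_v$. That cycle is empty or is the triangle $S_v$, so the syndrome is zero.

A word of $\mathcal D_v$ with zero syndrome, extended by zeros, belongs to $\mathcal C$.

*Cheap words.* Call a word *cheap* if it costs less than $q/3$. Let $W_v$ be the span of the cheap words of $\mathcal D_v$. Distinct cheap words have distinct syndromes, because otherwise their sum is a nonzero word of $\mathcal C$ of cost less than $q$. For the same reason, if there are three nonzero cheap words, their sum is zero. Hence the syndrome map is injective on $W_v$.

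Let $\mathcal D'_v$ consist of the words of $\mathcal D_v$ whose restriction to $E_c$ lies in $W_c$ for every child $c$. Let $\mathcal C_v\subseteq\mathcal D'_v$ be the subspace with zero syndrome. It has codimension at most two, and its nonzero words cost at least $q$. We claim that
$$\sigma(\mathcal C_v,t)\le36(m+1)^6e^{-qt/4}.\tag{4}$$

The words of $\mathcal C_v$ correspond to the cycles $y$ of $N_v$ that avoid $S_v$ and whose syndrome on each $S_c$ is that of a word in $W_c$. Here $y$ is taken modulo the triangles shared with children. Each coordinate of $\mathcal C_v$ is zero, a single coordinate of $y$, or the sum of two coordinates of $y$ in a shared triangle. Children with $W_c\ne0$ have non-empty disjoint sets $E_c$. So these children and the unshared elements of $N_v$ together number at most $m$.

*Case 1: $N_v$ is graphic.* Delete $S_v$ from the graph, and treat each child $c$ as follows.

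- If $W_c=0$, delete $S_c$.
- If $\dim W_c=1$, keep only the edge of $S_c$ that represents its nonzero syndrome.
- If $\dim W_c=2$, replace the triangle $S_c$ by a new vertex joined to its three vertices.

The cycle space of the resulting graph is isomorphic to $\mathcal C_v$. Every nonzero coordinate of $\mathcal C_v$ agrees with an edge coordinate. Transfer the hedges to these edges. The graph has at most $3m$ edges, so Lemma 6 gives (4).

*Case 2: $N_v$ is cographic.* The cycles $y$ are now the edge cuts of a graph $G$. Let $\mathcal C'$ be the subspace of $\mathcal C_v$ on which some given set of coordinates vanishes.

For each triangle shared with a child, the conditions defining $\mathcal C'$ confine the syndrome to a subspace of dimension $0$, $1$ or $2$. Choose the representative $y$ by requiring it to avoid three, two or one suitable edges of that triangle, respectively. All remaining conditions also require $y$ to avoid specified edges. Thus $\mathcal C'$ is isomorphic to the cut space of a contraction of $G$.

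This cut space has a basis of vertex stars, and each coordinate of $\mathcal C'$ is nonzero on at most four of them. A hedge $h$ whose coordinates have rank $g(h)$ on $\mathcal C'$ therefore meets at most $4g(h)$ basis words. Each basis word meets at least $q$ hedges, so
$$\sum_h g(h)\ge\frac q4\dim\mathcal C'.$$
Every contraction of the hedge polymatroid of $\mathcal C_v$ arises from such a $\mathcal C'$. Lemma 1 now gives (4).

*Case 3: $N_v$ arises from $R_{10}$.* Then $N_v$ has no triangle and has rank at most five. So $\mathcal C_v$ is isomorphic to the cycle space of a restriction of $N_v$ with at most $m$ elements. That restriction has at most $(m+1)^6$ circuits, and a union bound gives (4).

*Combining the nodes.* Suppose a nonzero word of $\mathcal C$ survives. Choose a lowest node $v$ such that $\mathcal D_v$ has a surviving word that is not cheap. The restrictions of this word to the children survive, so they are cheap. The word therefore lies in $\mathcal D'_v$.

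Moreover, $E_v$ is non-empty and differs from $E_c$ for every child $c$. The sets $E_v$ form a laminar family, so at most $2m$ nodes have this property. For each such node, Lemma 7 and (4) bound the probability of this event by
$$36(m+1)^6e^{-qt/8}+4e^{-qt/6}.$$
Summing over the nodes proves the proposition. ∎

### 4.3 Perturbations

*Proof of Theorem 2.* Let $\mathcal C_0$ be the row space of a regular matroid, and let $\mathcal C_1$ have codimension at most $p$ in both $\mathcal C_0$ and $\mathcal C$. Put $\theta=q/(p+1)$.

Start with $W=0$ and with no marked hedges. While some word of $\mathcal C_0\setminus W$ meets fewer than $\theta$ unmarked hedges, replace $W$ by its span with that word, and mark the hedges of that word.

After any number $i\le p+1$ of steps, fewer than $q$ hedges are marked, so $W\cap\mathcal C_1=0$. Since $\mathcal C_1$ has codimension at most $p$ in $\mathcal C_0$, the process stops within $p$ steps.

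Choose a set $J$ of coordinates such that projection maps $W$ bijectively onto $\mathbb F_2^J$. Let $\mathcal C_2$ consist of the words of $\mathcal C_0$ that vanish on $J$. It is the row space of a regular matroid. Its nonzero words lie outside $W$, so each meets at least $\theta$ unmarked hedges.

For every nonzero $x\in\mathcal C_1$, there is $w\in W$ such that $x+w$ is a nonzero word of $\mathcal C_2$. The words $x$ and $x+w$ meet the same unmarked hedges. Proposition 1, applied to $\mathcal C_2$ and the unmarked hedges, gives
$$\sigma(\mathcal C_1,t)\le O(m^7)e^{-\theta t/8}.$$
Lemma 7 then gives $\sigma(\mathcal C,t)\le O(m^7)e^{-\theta t/16}+2^pe^{-qt/2}$, as required. ∎

## 5 Min-Quotient in linear $k$-polymatroids

Fix $k$ and a finite field $\mathbb F$ of characteristic $p$. A polymatroid is *$\mathbb F$-representable* if $f(S)=\dim\sum_{e\in S}V_e$ for subspaces $V_e$ of a vector space over $\mathbb F$. Families are closed under isomorphism. Call a family *universal* if, for some $j\ge1$, it contains $j\cdot r_M$ for every $\mathbb F_p$-representable matroid $M$.

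**Theorem 3.** *Let $\mathcal F$ be a minor-closed family of $\mathbb F$-representable $k$-polymatroids.*

1. *If $\mathcal F$ is not universal, then it is reliable. Moreover, for each fixed $\alpha\ge1$, all non-empty quotients of size at most $\alpha q$ can be listed in randomized polynomial time from an evaluation oracle.*
2. *If $\mathcal F$ is universal, then it is not reliable. Moreover, Min-Quotient on $\mathcal F$ is NP-hard to approximate within any constant factor, even when a representation is given.*

*Proof of part 2.* The polymatroids $j\cdot r_M$ and $r_M$ have the same quotients. A representation of the first is obtained from $j$ copies of a representation of $M$. Approximating the minimum distance of a linear code over a fixed finite field within any constant factor is NP-hard [3]. This proves the hardness claim.

By the Gilbert–Varshamov bound, there are $\mathbb F_p$-representable matroids with $n$ elements, rank $n/2$ and cogirth $\Omega(n)$. The sample at time $1/4$ has fewer than $n/2$ elements with probability at least $1/2$. Hence $u(1/4)\ge1/2$, which rules out reliability. ∎

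From now on $\mathcal F$ is not universal. Constants may depend on $\mathcal F$.

A *code* is a subspace $\mathcal C\subseteq(\mathbb F^k)^{\mathcal N}$. Its polymatroid assigns to $S$ the dimension of the projection of $\mathcal C$ onto $S$. We consider only codes whose polymatroids lie in $\mathcal F$; every member of $\mathcal F$ arises in this way.

Contraction corresponds to *shortening*, which keeps the words that vanish on the contracted elements. Deletion corresponds to *puncturing*, which forgets the deleted elements. The *weight* of a word is the number of elements at which it is nonzero. A set is a cut exactly when it contains the support of a nonzero word, so $q$ is the least nonzero weight.

The *column* of $e$ is the linear map $A_e:\mathbb F^k\to\mathcal C^*$ that sends $y$ to the functional $x\mapsto\langle y,x(e)\rangle$. Its image is $V_e$. Two elements have the same column exactly when every word takes the same value at both.

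### 5.1 Growth and Counting

**Lemma 8.** *There is a constant $a$ such that a code of dimension $r$ has at most $(r+2)^a$ distinct columns.*

*Proof.* Let $H_d$ be the matroid of all nonzero $0/1$ vectors in $\mathbb F_p^d$. We first check that every $\mathbb F_p$-representable matroid is a minor of some $H_d$.

Take a representing matrix $(a_{hc})$ with entries in $\{0,\dots,p-1\}$. For each row $h$, introduce basis vectors $z_h,y_{h,1},\dots,y_{h,p-1}$. For each column $c$, introduce basis vectors $w_c,w'_c$. Represent $c$ by
$$w_c+w'_c+\sum_h\sum_{i\le a_{hc}}y_{h,i}.$$
Contract all $w_c$, all $w'_c$ and all $y_{h,i}+z_h$. Column $c$ becomes $-\sum_h a_{hc}z_h$, as required.

Since $\mathcal F$ is not universal, there is therefore a $d$ such that $j\cdot r_{H_d}\notin\mathcal F$ for all $1\le j\le k$.

We prove the lemma by induction on an upper bound $\kappa\le k$ for the dimensions of the $V_e$. The case $\kappa=0$ is immediate. Choose a maximal collection of elements $b_1,\dots,b_s$ whose subspaces have dimension $\kappa$ and form a direct sum $V_0$. Then $s\le r$.

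After contracting these elements, all subspaces have dimension less than $\kappa$. By induction, the remaining columns fall into polynomially many classes modulo $V_0$. It suffices to bound the number of columns in one class.

Write $\mathcal C^*=V_0\oplus Y$, and identify each $V_{b_i}$ with $\mathbb F^\kappa$. Columns in one class have the same $Y$-component. Each is therefore determined by its $s$ components in the $V_{b_i}$, which are $\kappa\times k$ matrices. By Lemma 2, it suffices to show that these matrix-valued functions have no $(d+1)$-cube.

Suppose they have one, with symbols $\alpha\ne\beta$. Renumber its positions as $0,1,\dots,d$, and contract all the other $b_i$. For each $S\subseteq\{1,\dots,d\}$ there is an element $e_S$ whose component is $\beta$ at the positions in $S$ and $\alpha$ at the other cube positions. Let $\iota_i$ be the inclusion of the $i$th summand. Then
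$$A_{e_S}=A_{e_\emptyset}+\sum_{i\in S}\iota_i(\beta-\alpha).$$

The image of $A_{e_\emptyset}$ meets the sum of the summands $1,\dots,d$ only in zero. Indeed, a vector in this image has the same component in all $d+1$ summands. If its component in summand $0$ and its $Y$-component vanish, the vector is zero.

So after contracting $e_\emptyset$, the element $e_S$ is represented by
$$\Big\{\sum_{i\in S}\iota_i(y):y\in\operatorname{im}(\beta-\alpha)\Big\}.$$
The elements $e_S$ with $S\ne\emptyset$ form $j\cdot r_{H_d}$, where $j=\operatorname{rank}(\beta-\alpha)\ge1$. This is a contradiction. ∎

We will use the following observation twice. If a family of words has a $2^\tau$-cube, then some $\tau$ of these words take pairwise different patterns on the $2^\tau$ cube positions. Any code containing these $\tau$ words has at least $2^\tau$ distinct columns.

**Lemma 9.** *There is a constant $b$ with the following property. If a code has at most $\Lambda g$ elements, where $\Lambda\ge1$, and all its nonzero words have weight at least $g$, then its dimension is at most $(\Lambda+2)^b$.*

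*Proof.* If $g<4$, the dimension is at most $4k\Lambda$. So assume $g\ge4$.

Let $B$ be a maximal set that contains the support of no nonzero word, and put $\nu=|\mathcal N\setminus B|$. The dimension is at most $k\nu$, and we may assume $\nu\ge2$. For each $e\notin B$, choose a nonzero word $c_e$ supported in $B+e$. Any two of these words differ on at least $g-2\ge g/2$ elements of $B$.

Sample $s=\lceil4\Lambda\ln\nu\rceil$ elements of $B$ uniformly and independently. A given pair of the words agrees on all sampled elements with probability at most $\nu^{-2}$. Hence there is a set $X\subseteq B$ with $|X|\le s$ on which all the $c_e$ are distinct.

Choose a constant $\tau$ with $2^\tau>(k\tau+2)^a$. Suppose the restrictions $c_e|_X$ have a $2^\tau$-cube, and let $c_{e_1},\dots,c_{e_\tau}$ be the words given by the observation. The words supported in $B\cup\{e_1,\dots,e_\tau\}$ form a shortened code of dimension at most $k\tau$. This code has at least $2^\tau$ distinct columns, contradicting Lemma 8.

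Lemma 2 now gives $\nu\le(4\Lambda\ln\nu+3)^{O(1)}$. Hence $\nu\le(\Lambda+2)^{O(1)}$. ∎

**Lemma 10.** *For every $\beta\ge1$ there is a constant $d_\beta$ with the following property. If all nonzero words of a code have weight at least $g$, then at most $(n+2)^{d_\beta}$ words have weight at most $\beta g$.*

*Proof.* Suppose these words have a $2^\tau$-cube. Take the $\tau$ words given by the observation, and shorten the code to the union of their supports. The resulting code has at most $\tau\beta g$ elements and at least $2^\tau$ distinct columns. By Lemmas 8 and 9,
$$2^\tau\le\big((\tau\beta+2)^b+2\big)^a.$$
This fails for a large enough constant $\tau$ depending on $\beta$. Lemma 2 completes the proof. ∎

### 5.2 Success Probability Analysis

A word *survives* a sample if it vanishes on all sampled elements.

**Lemma 11.** *Every $f\in\mathcal F$ of positive rank satisfies $u_f(t)\le(n+2)^{d_2+1}e^{-qt/2}$.*

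*Proof.* Expose the sample in stages $i=0,1,\dots,\lfloor\log_2n\rfloor$, where stage $i$ has length $2^{-i-1}t$.

Suppose that all nonzero words surviving before stage $i$ have weight at least $2^iq$. These words belong to a shortened code. By Lemma 10, at most $(n+2)^{d_2}$ of them have weight less than $2^{i+1}q$. Each survives stage $i$ with probability at most $e^{-qt/2}$.

If no stage fails, no nonzero word survives, since weights are at most $n$. A union bound over the stages proves the lemma. ∎

*Proof of Theorem 3, part 1.* Reliability follows from Lemma 11, because $\mathcal F$ is closed under deletion.

Put $D=\lceil(\alpha+3)^b\rceil$. The listing algorithm tries each possible value of $q$. It contracts the sample $Z$ at time $t=C\ln(n+2)/q$, where $C$ is a large constant depending on $\alpha$. If $f_Z$ has rank at most $kD$, it lists all quotients of $f_Z$. This takes polynomial time, because every closed set of $f_Z$ is the closure of at most $kD$ elements.

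Fix a non-empty quotient $Q$ with $|Q|\le\alpha q$. The sample avoids $Q$ with probability at least $(n+2)^{-C\alpha}$. Condition on this event. We show that $f_Z$ has rank at most $kD$ with probability at least $1/2$, in which case $Q$ is listed.

The *outer weight* of a word is its weight outside $Q$. Expose the sample in two equal stages. Words with outer weight in $[q/2,q]$ have total weight at most $(\alpha+1)q$, so Lemma 10 bounds their number by a polynomial. For large $C$, none of them survives the first stage, with probability at least $3/4$. Assume this happens.

Let $W$ be the set of first-stage survivors with outer weight less than $q/2$. The sum of two such words survives and has outer weight less than $q$. It therefore lies in $W$, and so $W$ is a subspace.

A uniformly random word of $W$ is nonzero at each element of the support of $W$ with probability at least $1/2$. Hence this support has fewer than $q$ elements outside $Q$, and at most $(\alpha+1)q$ elements in all. By Lemma 9, $\dim W\le D$. Choose a set $Y$ of at most $D$ elements on which no nonzero word of $W$ vanishes.

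Shorten the code on $Y$ and on the first-stage sample. Every remaining nonzero word has outer weight at least $q/2$. So puncturing $Q\setminus Y$ is injective, and it gives a code of minimum weight at least $q/2$. By Lemma 11, for large $C$ no nonzero word of this code survives the second stage, with probability at least $3/4$.

In that event, the words that survive both stages are determined by their values on $Y$. They form a space of dimension at most $kD$, as claimed.

Thus each such $Q$ is listed with inverse polynomial probability. Each run lists polynomially many quotients, so there are only polynomially many such $Q$. Polynomially many runs find them all with high probability. Finally, discard the quotients that are more than $\alpha$ times as large as the smallest non-empty one found. ∎

## 6 Conclusion

A bound on the failure probability of a random sample is enough for a contraction-based PTAS. It holds for unrestricted hedges in perturbed regular matroids. For linear polymatroids with elements of bounded rank, it holds exactly in the tractable minor-closed families, assuming NP ≠ RP.

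Three questions remain open here. First, are hedge polymatroids reliable over every proper minor-closed class of binary matroids? Theorem 2 makes this plausible in view of the structure theory announced in [10], but we have no proof. Second, can the exponent in Theorem 1 be reduced to $O(\log(2/\varepsilon))$? Third, does the FPT algorithm for hedge cuts [9] extend to any natural family that is not quotient-bounded?
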